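\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[teo]{Definition}
\newtheorem{example}[teo]{Example}
\def\remk{\medskip\noindent\textit{Remark:~}}

\newcommand{\bF}{\mathbb F}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Wb}{\overline W}
\newcommand{\Lb}{\overline{\mathcal L}}
\newcommand{\rb}{\bar\rho}
\newcommand{\rt}{\tilde\rho}
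\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sha}{Sha}

\title[Jannsen's Conjecture for Modular Forms]{Eisenstein Congruences and Jannsen's Conjecture for Modular Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Jannsen's conjecture on the vanishing of $H^2$ at each Tate twist $r>i+1$, where $i$ is the motivic weight, for newforms of even weight and their odd symmetric powers, at all but finitely many ordinary primes. This gives the rank formula of Bloch and Kato at these non-critical integers. The proof shows that a non-zero locally trivial class would force an Eisenstein system of Hecke eigenvalues to occur on a definite unitary group.
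\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f$ be a newform of even weight $k\geq 2$ and let $\fp\mid p$ be a prime of its coefficient field. Let $V_f$ be the attached $\fp$-adic Galois representation, with Hodge--Tate numbers $0$ and $k-1$.\footnote{The cyclotomic character $\epsilon$ has Hodge--Tate number $-1$. Its reduction modulo $p$ is $\omega$. We write $G_{K,S}$ for the Galois group of the maximal extension of $K$ unramified outside $S$ and $\infty$.} We study the Galois cohomology of $\Sym^mV_f(r)$ for twists $r$ beyond the critical strip.

For a smooth projective variety $X$ over a number field $K$, Jannsen \cite{Ja} conjectured that
\[
H^2\bigl(G_{K,S},H^i(X_{\overline K},\bQ_p(r))\bigr)=0\qquad\text{for } r>i+1.
\]
When $X$ is a point this is a theorem of Soul\'e \cite{So}, which rests on the finiteness of the even $K$-groups of rings of integers. In section \ref{sec-app} we obtain the following.

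\begin{teo}\label{thm-forms}
Let $K$ be a totally real or CM field, let $m\geq1$ be odd, and let $r>m(k-1)+1$. For all but finitely many primes $\fp$ at which $f$ is ordinary,
\[
H^2(G_{K,S},\Sym^mV_f(r))=0,\qquad \dim H^1_f(K,\Sym^mV_f(r))=\frac{m+1}{2}\,[K:\bQ].
\]
Here $S$ is any finite set containing the places that divide $p$ or the level of $f$.
\end{teo}

By the functional equation \cite{BLGGT}, the last number is the order of vanishing of $L(\Sym^m\bar f/K,s)$ at $s=m(k-1)+1-r$. So the second equality is the rank part of the Bloch--Kato conjecture \cite{BK} at this integer.

\begin{teo}\label{thm-curves}
Let $C$ be an elliptic curve without complex multiplication over a totally real field $F$, and let $j\geq2$. For all but finitely many $p$ such that $C$ is ordinary at all places above $p$,
\[
H^2(G_{F,S},V_pC(j))=0,\qquad \dim H^1_f(F,V_pC(j))=[F:\bQ]=\ord_{s=1-j}L(C,s),
\]
where $S$ contains the bad places and those above $p$.
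\end{teo}

Both results come from Theorem \ref{thm-main}, which treats symplectic representations of any dimension and does not assume that they are automorphic. We prove nothing for non-ordinary primes, for even $m$, or for the boundary twist $r=i+1$, which for an elliptic curve corresponds to $K_2$. The finite set of excluded primes depends on the twist.

The closest earlier result is due to Kato \cite{Ka}. For $m=1$, $K$ abelian and $p$ fixed, his Euler system gives the vanishing for all but finitely many $r$. To treat a given $r$ in that way one needs the non-vanishing of a $p$-adic $L$-value or of a $p$-adic regulator, which is not known. The situation for CM forms is similar \cite{Bars}. As far as we know, for a given elliptic curve and a given $j\ge2$ the conjecture was not known for any infinite set of primes. For adjoint representations, which have weight zero, the vanishing of Selmer groups has been proved by patching \cite{NT,AHTW}.

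Our method is a congruence between cusp forms and Eisenstein series. Deng \cite{De}, following Harder, derives such congruences from torsion in the cohomology of $\SL_2(\bZ)$ and proposes to attach Galois representations to the torsion classes. We go from a Galois cohomology class to a congruence. By duality, a failure of Jannsen's conjecture gives a locally trivial class $b\in H^1(W)$, where $W$ has positive weight. We combine $b$ with a class in $H^1(W^*)$ to get a representation with values in a degenerate matrix algebra (sections \ref{sec-gal} and \ref{sec-alg}). This is potentially congruent to a cusp form (section \ref{sec-cusp}). In the degenerate algebra, Taylor--Wiles primes remove every obstruction to lifting, so the two can be joined by families (section \ref{sec-lift}). Automorphy spreads along these families, and an Eisenstein system of eigenvalues then occurs on a definite unitary group, which is impossible (section \ref{sec-aut}).

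Several ingredients come from other work. Patching at a one-dimensional prime of characteristic $p$ is due to Skinner and Wiles \cite{SW}. It was combined with Taylor's Ihara avoidance \cite{Ta} in \cite{Th2,ANT}, and with ultrafilters in \cite{Pan}. Dotto and Thorne \cite{DT} work with patched Galois groups, and they record Pan's suggestion to use primes lying over the closed point of the local lifting rings. Potential modularity modulo a power of $p$ is used by Thorne \cite{Th3}. The use of a first-order deformation to control the lifting of a reducible representation appears in \cite{FKP}, and our algebra is close to the generalized matrix algebras of \cite{BC}.

\section{Galois Cohomology}\label{sec-gal}

Let $E/\bQ_p$ be a finite extension with integers $\cO$, uniformizer $\varpi$ and residue field $\bF$. We enlarge $E$ whenever convenient. Let $F$ be a totally real field and $S$ a finite set of finite places containing those above $p$.

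\begin{definition}
For a representation $W$ of $G_{F,S}$, put
\[
\Sha^1_S(F,W)=\ker\Bigl(H^1(G_{F,S},W)\to\bigoplus_{v\in S}H^1(F_v,W)\Bigr).
\]
We call $W$ \emph{ordinary} if at each $v\mid p$ it has a stable full flag whose graded characters, starting from the subobject, are de Rham with strictly increasing Hodge--Tate numbers at every embedding.
\end{definition}

\begin{teo}\label{thm-main}
Let $W$ be an $n$-dimensional representation of $G_{F,S}$ over $E$, with a perfect alternating pairing $W\times W\to E(-w)$, where $w$ is odd. Let $\Wb$ be its reduction. Assume $[F(\mu_p):F]>n+2$ and the following.
\begin{itemize}
\item[(a)] $W$ is ordinary and all its Hodge--Tate numbers are $\geq1$.
\item[(b)] The image of $G_{F(\mu_p)}$ in $\GL(\Wb)$ has no quotient of order $p$. The projectors onto the simple eigenvalues $\neq1$ of its elements span $\End(\Wb)$.
\item[(c)] Some $\gamma_0\in G_F$ acts on $\Wb$ by a scalar $\beta\in\bF_p^\times$, with $\beta^2\neq1$ and $\omega(\gamma_0)\neq\beta^i$ for $|i|\leq4$.
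\item[(d)] $H^0(F_v,\Wb)=H^0(F_v,W(1))=0$ for $v\mid p$, and $H^0(F_v,W^*)=0$ for the other $v\in S$.
\item[(e)] The groups $H^1(G_{F,S},\bF_p(w+1))$, $H^2(G_{F,S},\bF_p(w))$ and $H^0(F_v,\bF_p(w+1))$ for $v\in S$ vanish, and $\dim H^2(G_{F,S},\bF_p)<[F:\bQ]$.
\end{itemize}
Then $\Sha^1_S(F,W)=0$.
\end{teo}

\emph{Until the end of section \ref{sec-aut} we keep these hypotheses and suppose that $\Sha^1_S(F,W)\neq0$.}

By (b), $\Wb$ is absolutely irreducible, so after scaling the pairing $W$ has a self-dual stable lattice $T$. By (a), the Hodge--Tate numbers lie in $[1,w-1]$, and $w\geq3$. Put
\[
N=n+2,\qquad \chi_1=\epsilon^{(w+1-N)/2},\qquad V=T\otimes\chi_1,\qquad \chi_3=\chi_1\epsilon^{-w}.
\]
We write $N\times N$ matrices in blocks of sizes $1,n,1$. Give $\cO\oplus T\oplus\cO$ the alternating form which extends that of $T$ and pairs the two outer lines. Let $\dagger$ be its adjoint involution. Then $\chi_1\oplus V\oplus\chi_3$ takes values in $\GSp_N(\cO)$, has multiplier $\epsilon^{1-N}$, and is ordinary. Let $\rb$ be its reduction.

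The unipotent radical of the block lower triangular subgroup of $\GSp_N$ is a central extension of $\Hom(\chi_1,V)=T$ by $\Hom(\chi_1,\chi_3)=\cO(-w)$. For the block upper triangular subgroup the two pieces are $T^*$ and $\cO(w)$.

\begin{lemma}\label{lem-low}
There is a block lower triangular $\rho^{\rm low}:G_{F,S}\to\GSp_N(\cO)$ with diagonal $(\chi_1,V,\chi_3)$, which splits over $E$ at every $v\in S$, and whose class $b\in H^1(G_{F,S},T)$ is non-zero in $H^1(G_{F,S},\Wb)$.
\end{lemma}

\begin{proof}
The group $H^1(G_{F,S},T)$ is torsion free, so we can scale a non-zero element of $\Sha^1_S(F,W)$ to a class $b$ with non-zero reduction. By (e) and Poitou--Tate duality, $H^2(G_{F,S},\bF_p(-w))=0$ and $H^1(G_{F,S},\bF_p(-w))$ surjects onto $\bigoplus_{v\in S}H^1(F_v,\bF_p(-w))$. By Nakayama's lemma the same holds for $\cO(-w)$. The vanishing of $H^2$ shows that $b$ comes from a lower triangular homomorphism.

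For $v\mid p$, the group $H^1(F_v,T)$ is torsion free by (d), so $b$ vanishes in it. The restriction to $G_{F_v}$ is then given, up to conjugation, by a class in $H^1(F_v,\cO(-w))$. We remove these classes by twisting with a global central cocycle. At the other $v\in S$ the restriction splits over $E$, because $H^1(F_v,E(-w))=0$.
\end{proof}

\begin{lemma}\label{lem-up}
There is a block upper triangular $\rho^{\rm up}:G_{F,S}\to\GSp_N(\cO)$ with the same diagonal, which splits over $E$ at every $v\in S$ prime to $p$, and whose class $c\in H^1(G_{F,S},T^*)$ is non-zero in $H^1(G_{F,S},\Wb^*)$ and satisfies $c\cup b=0$ in $H^2(G_{F,S},\cO)$.
\end{lemma}

\begin{proof}
As $w$ is odd, the Euler characteristic formula gives
\[
\dim H^1(G_{F,S},W^*)=\tfrac n2[F:\bQ]+\dim H^2(G_{F,S},W^*).
\]
The last group surjects onto $\bigoplus_{v\in S}H^2(F_v,W^*)$. For $v\in S$ prime to $p$, (d) gives $\dim H^1(F_v,W^*)=\dim H^2(F_v,W^*)$. So the classes in $H^1(G_{F,S},T^*)$ which are torsion at all these $v$ form a saturated free submodule $H$ of rank at least $[F:\bQ]$.

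By (e), every submodule of $H^2(G_{F,S},\cO)$ has fewer than $[F:\bQ]$ generators. Hence the kernel of $\cup\, b$ on $H$ is not contained in $\varpi H$, which gives $c$. It comes from an upper triangular homomorphism because $H^2(G_{F,S},\cO(w))=0$. The local splitting follows from $H^1(F_v,E(w))=0$ for $v\nmid p$.
\end{proof}

\section{A Degeneration of the Matrix Algebra}\label{sec-alg}

\begin{definition}
Let $A$ be an $\cO$-algebra and $z\in A$. Put $D_z=\diag(z,1_n,z)$ and $e=D_0$. For $y=(y_1,y_3)\in A^2$ put $d(y)=\diag(y_1,0_n,y_3)$. Let $\cA(A,z)=A^2\oplus M_N(A)$, with the product
\[
(y,X)(y',X')=\bigl(yy',\ d(y)X'+Xd(y')+XD_z^2X'\bigr).
\]
Its unit is $((1,1),e)$. It has the anti-involution $((y_1,y_3),X)^\dagger=((y_3,y_1),X^\dagger)$ and the ideal $\cL(A,z)=\{y=0\}$, which is free of rank $N^2$. Put
\[
\jmath(y,X)=d(y)+D_zXD_z\in M_N(A),\qquad \GSp(\cA)=\{x\in\cA^\times: xx^\dagger=y_1y_3\}.
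\]
A homomorphism from a Galois group to $\cA^\times$ is \emph{normalized} if its $y$-coordinate is $(\chi_1,\chi_3)$.
\end{definition}

The map $\jmath$ is multiplicative and commutes with $\dagger$. If $z$ is not a zero divisor, then $(y,\jmath)$ embeds $\cA$ in $A^2\times M_N(A)$. The case $A=\cO[z]$ shows that the product is always associative.

For $z=0$, the entries of $X$ below the block diagonal, together with the diagonal $(y_1,X_{22},y_3)$, multiply like block lower triangular matrices. The same holds above the diagonal. So $\cA(A,0)$ surjects onto the algebra of pairs, one lower and one upper triangular matrix, with equal diagonal. The kernel consists of the entries $X_{11},X_{33}$, and the $11$ entry of a product is
\begin{equation}\label{eq-11}
y_1X'_{11}+X_{11}y_1'+X_{12}X'_{21}.
\end{equation}

\begin{prop}\label{prop-rho1}
The pair $(\rho^{\rm low},\rho^{\rm up})$ lifts to a continuous normalized homomorphism $\rho_1:G_{F,S}\to\GSp(\cA(\cO,0))$. We have $\jmath\rho_1=\chi_1\oplus V\oplus\chi_3$.
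\end{prop}

\begin{proof}
Given a symplectic pair and any value of $X_{11}$, exactly one value of $X_{33}$ gives an element of $\GSp(\cA(\cO,0))$. So this group is a central extension of the group of symplectic pairs by $\cO$. By \eqref{eq-11}, the obstruction to lifting is $\pm c\cup b=0$.
\end{proof}

Let $\rt:G_{F,S}\to\GSp(\cA(\bF,0))$ be the reduction of $\rho_1$, so that $\jmath\rt=\rb$. Let $L/F$ be the finite extension cut out by $\rt$ and $\omega$. We first show that $\rho_1$ can be moved away from $z=0$ locally.

\begin{prop}\label{prop-curves}
There is an integer $\ell\geq1$ such that, for every finite place $v$ of $F$, there is a continuous normalized homomorphism
\[
\rho_{1,v}:G_{F_v}\to\cA(\cO[[t]][1/p],\,p^\ell t)^\times
\]
with the following properties.
\begin{itemize}
\item[(1)] At $t=0$ it equals $\rho_1|_{G_{F_v}}$.
\item[(2)] For every $M$, it maps an open subgroup into $1+p^M\cA(\cO[[t]],p^\ell t)$.
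\item[(3)] If $v\mid p$, then $\jmath\rho_{1,v}$ has a stable full flag over the fraction field of $\cO[[t]]$. Its graded characters take values in $\cO[[t]]^\times$, and at $t=0$ they are those of the ordinary flag of $\chi_1\oplus V\oplus\chi_3$, in the same order.
\end{itemize}
\end{prop}

\begin{proof}
It suffices to get (1) and (3), with bounded denominators and continuity for the $(p,t)$-adic topology. Replacing $t$ by $pt$ and $\ell$ by $\ell+1$ then gives (2). For $v\notin S$ we lift the image of Frobenius, which is possible for any $\ell$.

Let $v\in S$. We may conjugate by units of $\cA(E,0)$ of the form $1+X$ with $X$ strictly block triangular, since the same formula defines a unit over $\cO[[t]][1/p]$. By Lemma \ref{lem-low} we may therefore assume that the lower entries of $\rho_1|_{G_{F_v}}$ vanish. If $v\nmid p$, Lemma \ref{lem-up} lets us assume the same for the upper entries. By \eqref{eq-11} and its analogue for $X_{33}$, the functions $a_i=X_{ii}/\chi_i$, for $i=1,3$, are homomorphisms $G_{F_v}\to E$. For $\ell$ large put
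\[
\zeta=p^\ell t,\qquad \chi_i'=\chi_i\exp(\zeta^2a_i):G_{F_v}\to\cO[[t]]^\times .
\]

We claim that the upper triangular part of $\rho_1|_{G_{F_v}}$ deforms to an upper triangular representation $r'$ over $\cO[[t]][1/p]$ with diagonal $(\chi_1',V,\chi_3')$. This is clear for $v\nmid p$.

For $v\mid p$, let $M$ be one of the $\cO[[t]]$-modules $\Hom(V,\chi_1')$, $\Hom(\chi_3',V)$, $\Hom(\chi_3',\chi_1')$. By local duality, $H^2(F_v,M)$ is the module of coinvariants of $M(-1)$. Before twisting by $\exp(\zeta^2a_i)$, it is killed by some $p^a$, by (d) and because $w\neq1$. For $\ell$ large the twist is trivial modulo $p^{a+1}$, so $H^2(F_v,M)$ is still killed by $p^a$, by Nakayama's lemma. Thus after inverting $p$ the group $H^2$ vanishes, and every $1$-cocycle modulo $t$ lifts. We lift the entries $12$ and $23$, then solve for the entry $13$, and then correct it by a cocycle so that it has the right value at $t=0$. This proves the claim.

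Now take $X_{22}=V$, take $X_{ii}=(\chi_i'-\chi_i)/\zeta^2$ for $i=1,3$, take the upper entries from $r'$, and take the lower entries to be zero. The image under $\jmath$ is the conjugate of $r'$ by $\diag(\zeta,1_n,\zeta^{-1})$. As $(y,\jmath)$ is injective, we have defined a homomorphism. It satisfies (1) and (3).
\end{proof}

We transport $\rho_{1,v}$ to the other decomposition groups at $v$ by conjugating with integral lifts of the elements $\rho_1(\gamma)$.

Let $G_F$ act on $\Lb=\cL(\bF,0)$ by conjugation through $\rt$. If $\gamma\in G_{F(\mu_p)}$ and $\alpha\neq1$ is a simple eigenvalue of $\gamma$ on $\Wb$, then $\alpha$ is a simple eigenvalue of $\rb(\gamma)$. Let $e_{\gamma,\alpha}\in\bF[\rt(\gamma)]$ be the corresponding idempotent. It lies in $\Lb$. The next lemma is where we use that $b$ and $c$ are both non-zero.

\begin{lemma}\label{lem-span}
The elements $e_{\gamma,\alpha}$ span $\Lb$. This remains true if $\gamma$ is restricted to a normal subgroup $G'$ of a subgroup $G\subset G_F$, provided that $G$ surjects onto $\Gal(L/F)$ and that $G'\subset G_{F(\mu_p)}$ has the same image in $\GL(\Wb)$ as $G_{F(\mu_p)}$.
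\end{lemma}

\begin{proof}
The product on $\Lb=M_N(\bF)$ is $(X,Y)\mapsto XeY$. Grade $\Lb$ by giving the block $22$ degree $0$, the four corners degree $2$, and the other blocks degree $1$. The action of $G$ preserves the associated decreasing filtration. The span $\Sigma$ of the idempotents is $G$-stable, and $\gr^0\Sigma=\End(\Wb)$ by (b).

If $\gamma\in G$ fixes $F(\Wb,\mu_p)$, then $\rt(\gamma)=1+x$ with $x$ of degree $\geq1$, and $\gamma-1$ acts on $\gr\Lb$ by the bracket with the degree one part of $x$. These degree one parts span a submodule of $\Wb\oplus\Wb^*$, where $\Wb$ sits diagonally in the blocks $21,32$ and $\Wb^*$ in the blocks $12,23$. Both projections of this submodule are non-zero. Indeed $b$ and $c$ are non-zero modulo $\varpi$, and they stay non-zero over $F(\Wb,\mu_p)$ because the central element $\gamma_0$ acts by $\beta^{\pm1}\neq1$. Since $\beta\neq\beta^{-1}$, the submodule is all of $\Wb\oplus\Wb^*$. So $\gr\Sigma$ is stable under brackets with $\Wb$ and with $\Wb^*$.

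Let $0\neq x\in\Wb^*$ have the row $x'$ in block $12$ and the column $x''$ in block $23$. For $Y$ in block $22$, the bracket $[x,Y]$ has entries $x'Y$ and $-Yx''$. Taking $Y$ of rank one with $Yx''=0$, we obtain in block $12$ any row that kills $x''$. As $n\geq2$, varying $x$ gives the whole block $12$, and then the whole block $23$. In the same way $\Wb$ gives the blocks $21$ and $32$. Finally, the brackets of $\Wb^*$ with the blocks $21,23$ give the corners $11,13$, and those of $\Wb$ give $31,33$.
\end{proof}

\section{Congruence with a Cusp Form}\label{sec-cusp}

We recall the facts on the Dwork family from \cite[\S\S4--5]{BLGHT}, in the form used in the proof of \cite[Theorem 3.1.2]{BLGGT}. Let $N_0$ be a large prime, and let $T_0=\mathbb P^1\setminus(\{\infty\}\cup\mu_{N_0})$ over $\bQ(\mu_{N_0})^+$. For each prime $\lambda\nmid2N_0$ of this field, with completed ring of integers $\cO_\lambda$, there is a lisse sheaf $\mathcal V_\lambda$ of free $\cO_\lambda$-modules of rank $N$ on $T_0$. It has a perfect alternating pairing into $\cO_\lambda(1-N)$, and the following hold.
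\begin{itemize}
\item[(D1)] The fibres at a point $t$ over a number field form a pure weakly compatible system with Hodge--Tate numbers $0,\dots,N-1$.
\item[(D2)] The geometric monodromy group of $\mathcal V_\lambda/\lambda$ is the full symplectic group.
\item[(D3)] If $v(t)<0$ and $v$ is prime to $N_0$ and to the residue characteristic of $\lambda$, then the monodromy operator of the fibre at $v$ is regular nilpotent.
\end{itemize}
For $\lambda\mid p$ the ring $\cO_\lambda$ is unramified and $p\geq7$. So (D2) implies that the geometric monodromy group of $\mathcal V_\lambda$ is $\Sp_N(\cO_\lambda)$ \cite{Va}.

\begin{prop}\label{prop-rho0}
There are a totally real finite extension $F'/F$, linearly disjoint from $L$, and a normalized lift $\rho_0:G_{F'}\to\GSp(\cA(\cO,p))$ of $\rt$, such that $\jmath\rho_0$ is attached to an ordinary regular algebraic cuspidal automorphic representation $\pi$ of $\GL_N$ over $F'$.
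\end{prop}

\begin{proof}
Choose $N_0$ unramified in $L$ and such that the order of $p$ modulo $N_0$ is divisible by $2[\bF:\bF_p]$. For $\lambda\mid p$, the residue field of $\cO_\lambda$ then contains $\bF$. Replace $F$ by $F(\mu_{N_0})^+$. Using a symplectic basis of $T$, we may form $\cA(\cO_\lambda,p)$.

For $\gamma\in G_F$, let $C(\gamma)$ be the set of all $\jmath(x)$, where $x\in\GSp(\cA(\cO_\lambda,p))$ lifts $\rt(\gamma)$ and has $y$-coordinate $(\chi_1(\gamma),\chi_3(\gamma))$. This set is non-empty: if $x$ is any lift with this $y$-coordinate, then $(xx^\dagger/y_1y_3)^{-1/2}x$ is a symplectic one. The set $C(1)$ is an open pro-$p$ subgroup of $\Sp_N(\cO_\lambda)$. Each $C(\gamma)$ is a coset of it with multiplier $\epsilon^{1-N}(\gamma)$, and $C(\gamma)C(\gamma')=C(\gamma\gamma')$.

Symplectic bases of $\mathcal V_\lambda$ modulo $C(1)$ form a finite \'etale cover of $T_{0,\overline F}$, which is connected by the monodromy statement. Twisting the Galois action by the cosets $C(\gamma)$ descends it to a curve $T_1$ over $F$. A point of $T_1(F')$ above $t$ gives a basis of $\mathcal V_{\lambda,t}$ in which each $\gamma\in G_{F'}$ acts by an element of $C(\gamma)$. As $(y,\jmath)$ is injective, such a point gives a lift $\rho_0$ with $\jmath\rho_0\simeq\mathcal V_{\lambda,t}$.

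If $\gamma$ is a complex conjugation, then $C(\gamma)$ contains an involution, since $C(1)$ is pro-$p$. All involutions of multiplier $-1$ are conjugate under $\Sp_N(\cO_\lambda)$. Hence $T_1$ has points at every real place. The theorem of Moret-Bailly \cite[Proposition 2.1]{HSBT} now gives a point over a totally real field $F'$, linearly disjoint from $L$, with $v(t)<0$ for all $v\mid p$.

By (D3) and purity, the fibres $\mathcal V_{\lambda',t}$ with $\lambda'\nmid p$ are irreducible, because the determinant of a proper subrepresentation would have the wrong weight at a place above $p$. An irreducible, regular, totally odd, essentially self-dual weakly compatible system becomes cuspidal automorphic over a totally real extension, which may be chosen linearly disjoint from a given field \cite[Theorem 5.4.1]{BLGGT}. This gives $\pi$ after enlarging $F'$. It has weight zero, and by (D3) it is a twist of the Steinberg representation at each place above $p$. So it is ordinary \cite[\S5]{Ger}.
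\end{proof}

We now replace $F$ by a soluble totally real extension of $F'$ with prescribed local behaviour \cite[Lemma 4.1.2]{CHT}, we enlarge $S$, and we choose a CM quadratic extension $K/F$. We arrange the following.
\begin{itemize}
\item[(B1)] $K$ is linearly disjoint from $L$ over the original base field. The extension $K/F$ is unramified at all finite places and split at $S$, and $g=[F:\bQ]$ is even.
\item[(B2)] $\rho_0$ and $\rho_1$ are unramified outside $S$, and $[F_v:\bQ_p]>N^2$ for $v\mid p$.
\item[(B3)] On $G_{F_v}$, for $v\in S$, the homomorphisms $\epsilon$, $\rho_0$ and $\rho_{1,v}$ are integral and congruent to $1$ modulo $p^{2\ell+1}$.
\end{itemize}
By (B1), hypotheses (b) and (c) hold over $K$, and $[K(\mu_p):K]>N$. Hypotheses (d) and (e) will not be used again. By (B3), inertia acts unipotently in $\jmath\rho_0$ and $\jmath\rho_{1,v}$ at the places $v\in S$ prime to $p$.

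\section{Lifting with Taylor--Wiles Primes}\label{sec-lift}

Let $\cB$ denote either $\cA$ or $M_N$, and let $\cL_\cB$ denote $\cL$ or $M_N$ accordingly. Define
\[
\cG_\cB(A)=(\cB(A)^\times\times A^\times)\rtimes\{1,\theta\},\qquad \theta(x,\nu)\theta^{-1}=(\nu\,(x^{\dagger})^{-1},\nu).
\]
For $\cB=M_N$ this is isomorphic to the group $\cG_N$ of \cite{CHT}. We only consider homomorphisms from $G_F$ whose $\nu$-coordinate is $\epsilon^{1-N}$, whose $\theta$-coordinate cuts out $K$, and which are normalized if $\cB=\cA$. Since $\theta$ commutes with the symplectic similitudes, each of $\rho_0,\rho_1,\rt,\rb$ defines such a homomorphism, which we denote by the same letter.

From now on $G_F$ acts on $\Lb_\cB=\cL_\cB(\bF)$ through $\cG_\cB(\bF)$, with $\theta$ acting by $-\dagger$. The two modules $\Lb_\cB$ have the same semisimplification. In both, a complex conjugation has invariants of dimension $N(N-1)/2$. Taking $\gamma_0\in G_K$, the eigenvalues of $\gamma_0$ on $\Lb_\cB$ are the $\beta^i$ with $|i|\leq2$. In particular $H^0(F,\Lb_\cB^*(1))=0$.

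\begin{lemma}\label{lem-tw}
Let $q=\dim H^1(G_{F,S},\Lb^*(1))$. For every $m\geq1$ there is a set $Q_m$ of $q$ places outside $S$, split in $K(\mu_{p^m})$, with Frobenius elements $\varphi_i$ and simple eigenvalues $\alpha_i\neq1$ of $\varphi_i$ on $\Wb$, such that the map
\[
H^1(G_{F,S},\Lb^*(1))\to\bF^q,\qquad \kappa\mapsto\bigl(\langle\kappa(\varphi_i),e_{\varphi_i,\alpha_i}\rangle\bigr)_i
\]
is injective.
\end{lemma}

\begin{proof}
Let $L_m=KL(\mu_{p^m})$. The group $\Gal(L_m/K)$ is an extension of $\Gal(K(\Wb,\mu_p)/K)$, in which $\gamma_0$ is central, by a $p$-group. On the composition factors of this $p$-group, $\gamma_0$ acts by scalars $\beta^i$ with $|i|\leq2$. On those of $\Lb^*(1)$ it acts by scalars $\omega(\gamma_0)\beta^i$ with $|i|\leq2$. By (c) and inflation--restriction, $H^1(\Gal(L_m/K),\Lb^*(1))=0$.

So a class $\kappa\neq0$ is non-zero on $G_{L_m}$. By (b), Lemma \ref{lem-span} applies to $G=G_K$ and $G'=G_{K(\mu_{p^m})}$. It gives $\gamma\in G'$, an eigenvalue $\alpha$ and $\tau\in G_{L_m}$ with $\langle\kappa(\tau),e_{\gamma,\alpha}\rangle\neq0$. Since $\kappa(\tau\gamma)=\kappa(\tau)+\kappa(\gamma)$, one of $\gamma$ and $\tau\gamma$ detects $\kappa$. We apply the Chebotarev density theorem and repeat.
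\end{proof}

Fix a non-principal ultrafilter on the integers $m$; the words ``almost all $m$'' refer to it. Let $G_m$ be the Galois group over $F$ of the maximal pro-$p$ extension of $KL$ unramified outside $S\cup Q_m$. The number of generators of $G_m$ is bounded independently of $m$.

\begin{definition}
Let $\Gamma$ be the inverse limit of the finite groups $H$ equipped with surjections $G_m\to H$ for almost all $m$. Two such systems of surjections are identified if they agree for almost all $m$.
\end{definition}

The group $\Gamma$ is topologically finitely generated. A continuous homomorphism from $\Gamma$ to a finite group is the same as a homomorphism from $G_m$ for almost all $m$. In particular $\rho_0$ and $\rho_1$ are homomorphisms of $\Gamma$. The group $\Gamma$ has a subgroup $\Gamma_K$ of index two, and it receives $G_{F_v}$ for $v\in S$. Frobenius lifts and generators of tame inertia at $Q_m$ give elements $\varphi_i,\sigma_i\in\Gamma_K$ for $1\leq i\leq q$. The eigenvalues $\alpha_i$ are constant for almost all $m$.

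\begin{definition}
Let $A$ be a complete Noetherian local $\cO$-algebra with residue field $\bF$, and let $z\in\fm_A$. A \emph{local datum} is a family of continuous homomorphisms $\rho_v:G_{F_v}\to\cB(A)^\times$, for $v\in S$, which are trivial modulo $\fm_A$ and are normalized if $\cB=\cA$.

A \emph{solution} is a continuous lift $\rho:\Gamma\to\cG_\cB(A)$ of $\rt$ (resp.\ $\rb$), together with elements $u_v\in1+\fm_A\cL_\cB(A)$, such that $\rho|_{G_{F_v}}=u_v\rho_vu_v^{-1}$ for $v\in S$ and
\begin{equation}\label{eq-tw}
\rho(\sigma_i)=1+(\vartheta_i-1)e_i\quad\text{for some }\vartheta_i\in1+\fm_A\qquad(1\leq i\leq q).
\end{equation}
Here $e_i\in A[\rho(\varphi_i)]$ is the idempotent belonging to $\alpha_i$.
\end{definition}

Put $\delta=N^2+q-gN(N-1)/2$.

\begin{prop}\label{prop-obs}
There is an integer $h_\cB\geq0$, with $h_\cA=0$, having the following property. Let $A$ be finite, with a local datum, and let $I\subset\fm_A$ be an ideal with $\fm_AI=0$. Then a solution over $A/I$ has a functorial obstruction in $I^{\oplus h_\cB}$ to lifting to $A$. If it vanishes, the lifts form a torsor under $I^{\oplus(\delta+h_\cB)}$.
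\end{prop}

\begin{proof}
We work with $G_{F,S\cup Q_m}$ for almost all $m$. For large $m$, the group $1+\fm_A$ is killed by $p^m$. So condition \eqref{eq-tw} is locally unobstructed: one lifts $\rho(\varphi_i)$ and $\vartheta_i$ separately. Its tangent space is the sum of the unramified classes and the line of homomorphisms from inertia to $\bF e_i$. The annihilator of this space consists of the unramified classes $\kappa$ with $\langle\kappa(\varphi_i),e_i\rangle=0$.

The obstruction theory relative to $S$ of \cite[\S\S2.2--2.3]{CHT} uses only the smoothness of the target group, so it applies here. By Poitou--Tate duality, the obstruction space is dual to
\[
\{\kappa\in H^1(G_{F,S},\Lb_\cB^*(1)):\ \langle\kappa(\varphi_i),e_i\rangle=0\text{ for all }i\}.
\]
Let $h_\cB$ be its dimension for almost all $m$. Lemma \ref{lem-tw} gives $h_\cA=0$.

A tangent vector is a cocycle satisfying the conditions at $Q_m$, together with a trivialization at each $v\in S$. In the Greenberg--Wiles formula each place of $Q_m$ contributes $1$, and each real place contributes $-N(N-1)/2$. The terms $H^0(F_v,\Lb_\cB)$ for $v\in S$ cancel against the choice of trivializations. The global $H^0$ and the coboundaries together contribute $N^2$. So the tangent space has dimension $\delta+h_\cB$.
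\end{proof}

\begin{cor}\label{cor-lift}
Let $\cB=\cA$. Given a local datum over $A$, every solution over a non-zero quotient $A/J$ lifts to a solution over $A$.
\end{cor}

\begin{proof}
For each $i$, the solutions over $A/\fm_A^i$ which agree with the given one modulo $\fm_A^i+J$ form a finite non-empty set. Take an element of the inverse limit.
\end{proof}

We now join $\rho_0$ to $\rho_1$ through a point of characteristic $p$. We use the two domains
\[
A_0=\cO[[z,z']]/(zz'-p^2),\qquad A_1=\cO[[s,s',t]]/(ss'-p^{2\ell})\quad\text{with } z=st,
\]
and the homomorphisms
\begin{align*}
x_0&:A_0\to\cO,\quad z,z'\mapsto p; & A_0&\to\bF[[u]],\quad z\mapsto u^2,\ z'\mapsto0;\\
x_1&:A_1\to\cO,\quad s,s'\mapsto p^\ell,\ t\mapsto0; & A_1&\to\bF[[u]],\quad s,t\mapsto u,\ s'\mapsto0.
\end{align*}

\begin{prop}\label{prop-fam}
For $\cB=\cA$ and $i=0,1$, there are a local datum $(\rho_v)$ and a solution over $A_i$ such that:
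\begin{itemize}
\item[(1)] the solution specializes to $\rho_i$ at $x_i$;
\item[(2)] $\jmath\rho_v$ is the constant representation $\jmath\rho_0|_{G_{F_v}}$ if $i=0$, and is $\jmath\rho_{1,v}$ if $i=1$;
\item[(3)] over $\bF[[u]]$ both local data are trivial, and the two solutions coincide.
\end{itemize}
\end{prop}

\begin{proof}
Write $(y,X)$ for $\rho_0|_{G_{F_v}}$ if $i=0$, and for $\rho_{1,v}$ if $i=1$. Its parameter is $\zeta=p$, resp.\ $\zeta=p^\ell t$. The ratio $\zeta/z\in A_i[1/p]$ equals $z'/p$, resp.\ $s'/p^\ell$. Define
\[
\rho_v=\bigl(y,\ D_{\zeta/z}XD_{\zeta/z}\bigr)=\bigl(y,\ e+D_{\zeta/z}(X-e)D_{\zeta/z}\bigr).
\]
By (B3), $\rho_v$ takes values in $1+p\,\cA(A_i,z)$. Since $D_zD_{\zeta/z}=D_\zeta$, it satisfies (2), and hence it is a homomorphism. It is trivial in characteristic $p$. At $x_i$ we have $\zeta/z=1$, so $\rho_i$, with all $u_v=1$, is a solution there.

By Corollary \ref{cor-lift}, $\rho_0$ lifts to a solution over $A_0$. Specializing gives a solution over $\bF[[u]]$ for the trivial local datum. Together with $\rho_1$, it forms a solution over $\cO\times_\bF\bF[[u]]$. This ring is a quotient of $A_1$, because $t\mapsto(0,u)$. We apply Corollary \ref{cor-lift} once more.
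\end{proof}

\section{Automorphic Points}\label{sec-aut}

Let $\Lambda$ be the power series ring in $gN$ variables over $\cO$ which parametrizes the tuples $(\psi_{v,1},\dots,\psi_{v,N})_{v\mid p}$ of characters of $\cO_{F_v}^\times$ trivial on the torsion subgroup. We view the $\psi_{v,i}$ as characters of inertia. Let $R_v^\square$ be the universal lifting ring of the trivial $N$-dimensional representation of $G_{F_v}$, and put
\[
R^{\rm loc}=\Lambda\,\widehat\otimes\,\widehat{\bigotimes}_{v\in S}R_v^\square.
\]

Let $\xi=(\xi_{v,i})$ be a family of $N$ characters of order dividing $p$ of the residue field units, at each $v\in S$ prime to $p$. We use two such families. One is $\xi=1$. The other is a fixed family $\xi'$ whose $N$ characters at each place are distinct.

Let $\cX^\xi\subset\Spec R^{\rm loc}$ be the product of the following closed conditions. At $v\mid p$ we take the closure of the characteristic zero points having a stable full flag with inertial characters $\psi_{v,1},\dots,\psi_{v,N}$. At $v\nmid p$ we require inertia to have characteristic polynomial $\prod_i(X-\xi_{v,i}^{-1})$. Put $d_0=1+N^2|S|+gN(N+1)/2$. For $E$ large the following hold, by \cite[\S3]{Ta}, \cite[\S3]{Ger}, \cite[\S3.3]{Th2} and \cite[Lemma 3.3]{BLGHT}.
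\begin{itemize}
\item[(L1)] Each irreducible component of $\cX^1$ or $\cX^{\xi'}$ is geometrically irreducible of dimension $d_0$, with generic point of characteristic zero. The space $\cX^{\xi'}$ is irreducible.
\item[(L2)] $\cX^1$ and $\cX^{\xi'}$ have the same special fibre. Each generic point of this fibre lies on exactly one component of $\cX^1$.
\end{itemize}

Let $R$ be the $R^{\rm loc}$-algebra which represents the solutions for $\cB=M_N$. By Proposition \ref{prop-obs}, with $h=h_{M_N}$,
\[
R\simeq R^{\rm loc}[[t_1,\dots,t_{\delta+h}]]/(F_1,\dots,F_h).
\]
Let $\phi:\Spec R\to\Spec R^{\rm loc}$ be the projection. Let $U\subset\Spec R$ be the open set where $(\partial F_i/\partial t_j)$ has rank $h$. We call a point of $\Spec R$ \emph{irreducible} if $\rho|_{\Gamma_K}$ is absolutely irreducible there; this is also an open condition. The proof of the next lemma is given in section \ref{sec-ca}.

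\begin{lemma}\label{lem-ca}
The map $\phi$ is flat on $U$. Let $\cC\subset\Spec R^{\rm loc}$ be closed and irreducible, let $Z$ be a component of $\phi^{-1}(\cC)$, and let $x\in Z\cap U$.
\begin{itemize}
\item[(1)] $\dim Z=\dim\cC+\delta$.
\item[(2)] $Z$ contains every generization $x'$ of $x$ with $\phi(x')=\phi(x)$.
\item[(3)] If $\phi(x)$ is the closed point and $\cC$ is geometrically irreducible, then $Z$ is the only component of $\phi^{-1}(\cC)$ through $x$.
\end{itemize}
\end{lemma}

Apply $\jmath$ to the solutions of Proposition \ref{prop-fam}. The graded characters of the flags of $\jmath\rho_0$ and $\jmath\rho_{1,v}$ are congruent to $1$ modulo $p$ by (B3), so they are trivial on torsion and define maps $\Lambda\to A_i$. We obtain morphisms
\[
\Spec A_0\longrightarrow\Spec R\longleftarrow\Spec A_1,
\]
both lying over $\cX^1$. We keep the names $x_0,x_1$ for the images of these points. The two morphisms agree on $\Spec\bF[[u]]$. Let $x_*$ be the image of its generic point. Then $\phi(x_*)$ is the closed point of $\Spec R^{\rm loc}$.

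\begin{lemma}\label{lem-smooth}
The points $x_0$ and $x_*$ are irreducible and lie in $U$.
\end{lemma}

\begin{proof}
Each comes from a solution for $\cA$ over a discrete valuation ring $B$ in which $z\neq0$. By Lemma \ref{lem-span}, and since $\bar\chi_1\neq\bar\chi_3$ on $G_K$, the group $\rt(G_K)$ spans $\cA(\bF,0)$. By Nakayama's lemma the image of $\Gamma_K$ spans $\cA(B,z)$. As $\jmath\cL(B,z)$ has finite colength in $M_N(B)$, the point is irreducible.

Let $\mathcal T$ be the module of continuous $R^{\rm loc}$-derivations $R\to B$. Its rank is $\delta+h$ minus the rank of the Jacobian matrix. Its elements are cocycles and local trivializations with values in $M_N(B)$. Those with values in $\jmath\cL(B,z)$ form a submodule $\mathcal T'$ of the same rank, and they are first-order deformations of the solution for $\cA$. So $\mathcal T'/\fm_B\mathcal T'$ embeds in the tangent space of Proposition \ref{prop-obs} for $\cA$, which has dimension $\delta$. Hence the Jacobian matrix has rank $h$.
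\end{proof}

Let $G$ be the unitary group of rank $N$ for $K/F$ which is compact at infinity and quasi-split at all finite places. It exists by (B1). Its arithmetic stabilizers have order prime to $p$, because $[K(\mu_p):K]>N$. By \cite{La}, the base change of $\pi$ to $K$ descends to $G$, and every automorphic representation of $G$ has a base change which is an isobaric sum of discrete representations.

Consider an automorphic representation of $G$ with residual representation $\rb|_{G_K}$. A non-cuspidal discrete summand would force two eigenvalues of $\rb(\gamma_0)$ to have ratio $\omega(\gamma_0)$, which (c) excludes. So all summands are cuspidal. Hence its local components at split places are generic. By the Jacquet--Shalika bound, at an unramified split place $v$ each eigenvalue $\alpha$ of geometric Frobenius satisfies
\begin{equation}\label{eq-js}
q_v^{(N-2)/2}<|\alpha|<q_v^{N/2}.
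\end{equation}

For $Q=\emptyset$ or $Q=Q_m$, consider the dual of the space of ordinary $p$-adic forms on $G$ of the following level. It is hyperspecial outside $S\cup Q$, it is Iwahori with character $\xi$ at the places of $S$ prime to $p$, and at $Q$ it is the mirabolic Taylor--Wiles level of \cite{CHT}. Localize at $\rb$ and at the eigenvalues $\alpha_i$, and restrict to the component $\Spec\Lambda$ of weight space. Call the result $M^\xi_Q$. Let $\Delta_Q$ be the product of the $p$-parts of the unit groups of the residue fields at $Q$.

We use the following facts from \cite[\S3]{CHT}, \cite[\S\S2, 4]{Ger} and \cite[\S\S5, 8]{Th1}; see \cite[\S4]{Th2} for reducible $\rb$. Irreducibility of $\rb$ enters their proofs only to give generic local components, which we have, and to replace a pseudocharacter by a representation, which we do not need.
\begin{itemize}
\item[(A1)] $M^\xi_Q$ is finite free over $\Lambda[\Delta_Q]$, and its $\Delta_Q$-coinvariants are $M^\xi_\emptyset$. Moreover $M_Q^1/\varpi\simeq M_Q^{\xi'}/\varpi$. These identifications respect the Hecke operators.
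\item[(A2)] The Hecke operators define a conjugate self-dual pseudocharacter of $G_{K,S\cup Q}$ lifting $\tr\rb$. The Galois representation of each classical eigenform lies over $\cX^\xi$ and is ordinary. It satisfies \eqref{eq-tw}, with $\vartheta_i$ given by a generator of the $i$-th factor of $\Delta_Q$. An identity between Hecke operators that holds on all classical eigenforms holds on $M_Q^\xi$.
\item[(A3)] A system of eigenvalues in $M^\xi_\emptyset$ is classical if its characters $\psi_{v,i}$ are algebraic with strictly increasing Hodge--Tate numbers.
\end{itemize}

Let $S_\infty=\Lambda[[\bZ_p^q]]$, which surjects onto each $\Lambda[\Delta_{Q_m}]$. Let $M^\xi_\infty$ be the inverse limit, over the open ideals $J\subset S_\infty$, of the ultraproducts of the modules $M^\xi_{Q_m}/J$. By (A1), it is finite free over $S_\infty$, its $\bZ_p^q$-coinvariants are $M^\xi_\emptyset$, and $M^1_\infty/\varpi\simeq M_\infty^{\xi'}/\varpi$.

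The groups $G_m$ are boundedly generated, so the pseudocharacters modulo $J$ factor through finite quotients of bounded order \cite[\S3]{Che}. Therefore the universal pseudodeformation $\Lambda$-algebra $P$ of $\tr\rb|_{\Gamma_K}$ acts on $M_\infty^\xi$. Let $\bT^\xi$ be its image. It contains $S_\infty$, since $\vartheta_i=\tr\rho(\sigma_i)-N+1$. So $\bT^\xi$ is a finite torsion-free $S_\infty$-algebra.

\begin{definition}
Let $Y^\xi\subset\Spec R$ be the inverse image of $\Spec\bT^\xi$ under the map given by $\tr\rho|_{\Gamma_K}:P\to R$.
\end{definition}

The closed sets $Y^1$ and $Y^{\xi'}$ have the same points of characteristic $p$. By Proposition \ref{prop-rho0} and (B3), $x_0\in Y^1$.

\begin{prop}\label{prop-Y}
Let $Z$ be a component of $Y^\xi$ through an irreducible point of $U$. Then $Z$ is a component of $\phi^{-1}(\cC)$ for some component $\cC$ of $\cX^\xi$.
\end{prop}

\begin{proof}
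The properties in (A2) give the characteristic polynomials of inertia at $S$. They also give identities $\tr(\rho(\gamma)\Theta)=0$ for all $\gamma$. Here $\Theta$ is either the difference of the two sides of \eqref{eq-tw}, or a product
\[
(\rho(\tau_1)-\psi_{v,1}(\tau_1))\cdots(\rho(\tau_N)-\psi_{v,N}(\tau_N))
\]
with $\tau_1,\dots,\tau_N$ in the inertia group at $v\mid p$. These identities pass to $\bT^\xi$. For an absolutely irreducible representation whose trace factors through $\bT^\xi$, they imply $\Theta=0$.

Let $\mathcal Y$ be the scheme over $\bT^\xi$ which parametrizes the $\cG_N$-valued representations of $\Gamma$ with the given trace on $\Gamma_K$. It is of finite type, because the Cayley--Hamilton quotient of $\bT^\xi[[\Gamma_K]]$ is a finite $\bT^\xi$-module \cite[Proposition 3.6]{WE}. Over the absolutely irreducible locus this quotient is an Azumaya algebra \cite[\S2]{Che}. There the representations of $\Gamma_K$ form a torsor under $\mathrm{PGL}_N$. By Schur's lemma, their extensions to $\Gamma$ form a $\mathbb G_m$-torsor over the open and closed subset where the self-duality has the right sign, and there are none elsewhere. So over this locus $\mathcal Y$ is smooth of relative dimension $N^2$.

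Complete $\mathcal Y$ at $\rb$ and adjoin the $N^2|S|$ coordinates of the $u_v$. The resulting scheme has the same irreducible points as $Y^\xi$, since \eqref{eq-tw} is automatic at such points. Every component of $\Spec\bT^\xi$ dominates $\Spec S_\infty$. By the dimension formula and excellence, $Z$ dominates $\Spec S_\infty$ and
\[
\dim Z=(1+gN+q)+N^2+N^2|S|=d_0+\delta .
\]

Thus the generic point of $Z$ has characteristic zero, and the characters $\psi_{v,i}$ are distinct there. The vanishing of the products $\Theta$, together with the characteristic polynomials, gives an inertia-stable flag with these graded characters \cite[\S6.2]{ACC}. This flag is unique, so it is stable under $G_{F_v}$. Hence $Z$ lies over a component $\cC$ of $\cX^\xi$. We conclude by (L1) and Lemma \ref{lem-ca}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
We first pass from $x_0$ to $x_*$. Let $Z_0$ be a component of $Y^1$ through $x_0$. By Proposition \ref{prop-fam}(2), the generic point of $\Spec A_0$ and the point $x_0$ have the same image in $\Spec R^{\rm loc}$. By Lemma \ref{lem-smooth}, Proposition \ref{prop-Y} and Lemma \ref{lem-ca}(2), $Z_0$ contains the image of $\Spec A_0$. Hence $x_*\in Y^1$.

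Since $x_*$ has characteristic $p$, it also lies in $Y^{\xi'}$. By Proposition \ref{prop-Y}, $Y^{\xi'}$ contains a component of $\phi^{-1}(\cX^{\xi'})$ through $x_*$. By (L1) and Lemma \ref{lem-ca}(3), there is only one such component. So by (L2), every generization of $x_*$ which has characteristic $p$ and lies over $\cX^1$ belongs to $Y^1$.

We next pass from $x_*$ to $x_1$. The image of $\Spec A_1$ is irreducible and contains $x_*$. So it lies in a component $Z_1$ of $\phi^{-1}(\cC)$ through $x_*$, for some component $\cC$ of $\cX^1$. Let $\eta$ be a generic point of the special fibre of $\cC$. By flatness, $x_*$ has a generization $x'$ above $\eta$. It is irreducible, it lies in $U$, and we have just seen that it lies in $Y^1$.

By Proposition \ref{prop-Y}, a component of $Y^1$ through $x'$ is a component of $\phi^{-1}(\cC')$, for some component $\cC'$ of $\cX^1$ containing $\eta$. By (L2), $\cC'=\cC$. This component passes through $x_*$, so it equals $Z_1$ by Lemma \ref{lem-ca}(3). Hence $x_1\in Y^1$.

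At $x_1$ all the $\vartheta_i$ equal $1$. So the pseudocharacter of $\jmath\rho_1=\chi_1\oplus V\oplus\chi_3$ occurs in the support of $M^1_\emptyset$. By Proposition \ref{prop-curves}(3) and (A3), it comes from an automorphic representation of $G$. But $\chi_1$ takes the value $q_v^{(N-1-w)/2}$ on a geometric Frobenius element, and $w\geq3$. This contradicts \eqref{eq-js}. Therefore $\Sha^1_S(F,W)=0$.
\end{proof}

\remk If $W$ has a Hodge--Tate number equal to $0$, then $\chi_1\oplus V\oplus\chi_3$ has a repeated Hodge--Tate number and (A3) does not apply. This is why the twist $r=i+1$ is left open.

\section{Application to Modular Forms}\label{sec-app}

\begin{lemma}\label{lem-e}
Fix $F$, an odd integer $w\geq3$ and a finite set $S_0$ of finite places. Then hypothesis (e) holds for $S=S_0\cup\{v\mid p\}$ and all large $p$.
\end{lemma}

\begin{proof}
For $i\geq2$ and $p$ odd, $H^2(G_{F,S},\bZ_p(i))$ is a quotient of the $p$-part of the finite group $K_{2i-2}(\cO_{F,S_0})$ \cite{So,DF}. So $H^2(G_{F,S},\bF_p(i))=0$ for $i=w,w+1$ and $p$ large. The local invariants of $\bF_p(w+1)$ vanish once $p$ is unramified in $F$, $p>w+2$, and $p\nmid q_v^{w+1}-1$ for $v\in S_0$. As $w+1$ is even, the Euler characteristic formula then gives $H^1(G_{F,S},\bF_p(w+1))=0$.

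If moreover $p$ does not divide the class number of $F$, class field theory gives $\dim H^1(G_{F,S},\bF_p)\leq[F:\bQ]$. The dimension of $H^2(G_{F,S},\bF_p)$ is one less than that of $H^1(G_{F,S},\bF_p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-forms}]
Put $W=(\Sym^mV_f)^*(1-r)$ and $w=2r-2-m(k-1)$. Then $w$ is odd, $W$ is ordinary, and its smallest Hodge--Tate number is $r-1-m(k-1)\geq1$. By local-global compatibility, at any $v\nmid p$ the eigenvalues of geometric Frobenius on $W$ have absolute value at least $q_v$. So $W$ has no local invariants at any finite place of any number field, $H^1_f(K_v,W)=0$ for all finite $v$, and $\Sha^1_S(K,W)$ does not depend on $S$.

By Poitou--Tate duality, $H^2(G_{K,S},W^*(1))$ is dual to $\Sha^1_S(K,W)$, and $H^1_f(K,W^*(1))=H^1(G_{K,S},W^*(1))$. In view of the Euler characteristic formula, it suffices to prove $\Sha^1_S(K,W)=0$.

This group injects into its analogue over any finite extension. As $k$ is even, the character of $f$ is even. So we may assume that $K$ is a CM quadratic extension of a totally real field $F$ over which this character is trivial. Then
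\[
\Sha^1_S(K,W)=\Sha^1_S(F,W)\oplus\Sha^1_S(F,W\otimes\psi),
\]
where $\psi$ is the character of $K/F$ and $S$ contains its ramified places. Both $W$ and $W\otimes\psi$ carry an alternating pairing into $E(-w)$. We check the hypotheses of Theorem \ref{thm-main} for them when $p$ is large.

We have seen (a), and (e) is Lemma \ref{lem-e}. In (d), the condition at $v\nmid p$ follows from the bound on Frobenius eigenvalues. At $v\mid p$, inertia acts on the composition factors of $\Wb$ with exponents in $[1,w-1]$, hence non-trivially. Also $W(1)$ is crystalline and pure of weight $w-2>0$, so it has no invariants. It remains to check (b) and (c). Let $x$ be a primitive root modulo $p$.

Suppose that $f$ has no complex multiplication. By \cite{Ri}, there is an open subgroup $H\subset G_K$, independent of $p$, whose image under $(\overline V_f,\omega)$ is, for large $p$,
\[
\{(X,a)\in\GL_2(\bF')\times\bF_p^\times:\ \det X=a^{1-k}\}
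\]
for some subfield $\bF'\subset\bF$. The element $(x^{1-k},x^2)$ acts on $\Wb$ by $\beta=x^{-w}$. This gives (c) once $p>4w+3$.

The image of $G_{F(\mu_p)}$ contains the perfect group $\SL_2(\bF')$ with bounded index, so it has no quotient of order $p$. The element $\diag(x,x^{-1})$ has distinct eigenvalues $\neq1$ on $\Wb$. So the span of the projectors contains all diagonal matrices, and it is stable under $\SL_2(\bF_p)$. For large $p$, $\End(\Wb)$ is the sum of the distinct irreducible modules $\Sym^{2i}$ for $0\leq i\leq m$, and each contains a non-zero diagonal matrix. This gives (b).

Suppose that $f$ has complex multiplication by $M$. Then $p$ splits in $M$, and $W$ is an orthogonal sum of two-dimensional representations induced from $M$. We treat each summand separately. Let $a<a'$ be its Hodge--Tate numbers, so that $a+a'=w$. The inertia groups above $p$ generate the elements which act on $(\Wb,\mu_p)$ by
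\[
\bigl(\diag(x_1^{-a}x_2^{-a'},\,x_1^{-a'}x_2^{-a}),\ x_1x_2\bigr),\qquad x_1,x_2\in\bF_p^\times .
\]
Taking $x_1=x_2=x$ gives (c). Taking $x_1=x_2^{-1}=x$ gives the diagonal projectors. For large $p$ we have $M\not\subset F(\mu_p)$, so some element of $G_{F(\mu_p)}$ is antidiagonal with eigenvalues $\pm\sqrt{-1}$. Its projectors and their diagonal conjugates give the rest of $\End(\Wb)$. The image has order prime to $p$, so (b) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-curves}]
Take $W=(V_pC)^*(1-j)$. Its Hodge--Tate numbers are $j-1$ and $j$, and $w=2j-1$. The preceding proof applies with $k=2$ and $m=1$, using Serre's open image theorem \cite{Se} in place of \cite{Ri}.
\end{proof}

\begin{example}
Let $C$ be any elliptic curve over $\bQ$ and let $j\geq2$. Then $H^1_f(\bQ,V_pC(j))$ is one-dimensional for a set of primes $p$ of density one, or of density at least one half if $C$ has complex multiplication.
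\end{example}

\begin{example}
Let $\Delta=\sum\tau(n)q^n$ and let $r\geq13$. Then $H^2(\bZ[1/p],V_\Delta(r))=0$ for all but finitely many $p$ with $p\nmid\tau(p)$.
\end{example}

\section{A Lemma of Commutative Algebra}\label{sec-ca}

\begin{proof}[Proof of Lemma \ref{lem-ca}]
The ring $R^{\rm loc}$ is excellent, so the map $R^{\rm loc}\to R^{\rm loc}[[t_1,\dots,t_{\delta+h}]]$ is flat with geometrically regular fibres. The derivations $\partial/\partial t_j$ act on these fibres. By the Jacobian criterion, at a point of $U$ the $F_i$ form part of a regular system of parameters of the fibre, also after any finite extension of its ground field. Hence $\phi|_U$ is flat with geometrically regular fibres.

Let $B$ be the coordinate ring of $\cC$, a complete local domain. Near $x$ the $F_i$ form a regular sequence in the catenary domain $B[[t_1,\dots,t_{\delta+h}]]$. So $Z$ has codimension $h$ in its spectrum, which gives (1).

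Let $R_x'$ be the local ring of $R\otimes_{R^{\rm loc}}B$ at $x$, and let $\Phi$ be its fibre over $\phi(x)$. By (1) and catenarity $R'_x$ is equidimensional. By flatness its dimension is $\dim B_{\phi(x)}+\dim\Phi$. The closed subset of $\Spec R'_x$ defined by $Z$ therefore meets $\Phi$ in dimension at least $\dim\Phi$. Since $\Phi$ is the spectrum of a regular local ring, it is irreducible, and so it is contained in $Z$. This is (2).

For (3), let $\widetilde B$ be the normalization of $B$. It is finite over $B$ and local. Its residue field is $\bF$, because $\cC$ is geometrically irreducible. Since $\phi(x)$ is the closed point, $R_x'\otimes_B\widetilde B$ is local. It is flat over the normal ring $\widetilde B$ with regular fibres, so it is normal, and hence a domain. Its spectrum surjects onto $\Spec R'_x$, which is therefore irreducible.
\end{proof}

\end{document}
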